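\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\nb}{\overline{\mathfrak{n}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\pr}{pr}

\title{Unitary representations occurring in $L^2(G/H)$\\ for a reductive subgroup $H$}
\author{Claude}
\date{Autonomous unpublished manuscript}

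\begin{document}
\maketitle

\begin{abstract}
For a reductive subgroup $H$ of a real reductive group $G$, we study the module generated by the trivial $H$-type through its Jacquet module.
We deduce that every irreducible representation in the support of $L^2(G/H)$ is contained in a representation unitarily induced from a weakly fair $A_{\mf q}(\lambda)$, with a Levi subalgebra determined by $G/H$.
The fair range does not suffice.
This answers a question of Harris and Oshima for reductive $H$.
\end{abstract}

\section{Introduction}
Let $G$ be a real reductive group and $H$ a reductive subgroup.
The orbit method predicts the shape of the irreducible representations which occur in $L^2(G/H)$.
For symmetric spaces the prediction follows from the Plancherel formula~\cite{BS,De} and the description of the discrete series~\cite{OM,Vo88}.
Other cases have been treated in special families, for instance in~\cite{GG,Ko92}; see~\cite{MO} for recent work.
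To what extent the discrete series is cohomologically induced is asked in~\cite{KKOS} even for real spherical spaces (see also~\cite[\S3]{Ko22}).

Harris and Oshima~\cite{HO} consider the Levi subalgebra $\mf l_X$ which stabilizes a generic point of the moment image of $X=G/H$.
They prove that a representation in the support of $L^2(X)$ is the quantization of a semisimple orbit with stabilizer conjugate to $\mf l_X$, provided that its infinitesimal character is far from the walls.
They ask whether \emph{every} representation in the support is a constituent of such a quantization, or a limit of such constituents~\cite[Question~2]{HO}.
As they note, this holds for symmetric spaces, and by Benoist and Kobayashi~\cite{BK} it holds when $\mf l_X$ is a Cartan subalgebra.

Here we answer the question for reductive $H$.
The answer is no, but it becomes yes when one strict inequality is replaced by a weak one.

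Let $G$ be an open subgroup of a real form of a connected complex reductive group $G_\C$,
$\theta$ a Cartan involution,
and $H\subset G$ a closed subgroup with finitely many components whose complexified Lie algebra $\mf h$ is that of a connected reductive algebraic subgroup $H_\C$.
Let $\rho_0$ be half the sum of the positive roots of $\mf l_X$,
$F_\mu$ the irreducible finite-dimensional module with extreme weight $\mu$,
$|F|$ the largest norm of a weight of $F$,
and $\pr_\zeta$ the projection to the generalized infinitesimal character $\zeta$.
Our first result is algebraic.

\begin{thm}[Theorem~\ref{thm:special}]\label{thm:A}
There is a constant $C$ with the following property.
Let $E$ be a $\mf g$-module with infinitesimal character $\Lambda$, generated by a nonzero $\mf h$-fixed vector.
For every positive integer $n$ there are a weight $\mu$ and a finite-dimensional module $F$ such that
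\[
	|\mu-n\re\Lambda|\le C,\qquad |F|\le n|\rho_0|+C,\qquad
	\bigl(\pr_{\Lambda+\mu}(E\otimes F_\mu)\otimes F\bigr)^{\mf h}\ne0 .
\]
\end{thm}

A \emph{datum} for $X$ is a triple $\bd=(P,\mf q,\lambda)$ of the following kind.
\begin{itemize}
\item $P=MAN$ is a parabolic subgroup of $G$ with its Langlands decomposition.
\item $\mf q=\mf l\oplus\mf u$ is a $\theta$-stable parabolic subalgebra of $\mf m$, and $\mf l\oplus\mf a$ is $G_\C$-conjugate to $\mf l_X$.
\item $\lambda=\theta\lambda$ is the differential of a unitary character of the normalizer $L$ of $\mf q$ in $M^\circ$, and it is \emph{weakly fair}:
\begin{equation}\label{eq:fair}
	(\lambda+\rho(\mf u),\alpha)\ge0\quad\text{for all roots $\alpha$ of $\mf u$}.
\end{equation}
\end{itemize}
The derived functor module $A_{\mf q}(\lambda)$ of $M^\circ$ is unitary or zero~\cite{Vo84}.
For $\nu\in\mf a^*$ put
\[
	I(\bd,\nu)=\Ind_{M^\circ AN}^G\bigl(A_{\mf q}(\lambda)\otimes e^\nu\otimes1\bigr).
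\]
Its infinitesimal character is $\zeta_\bd+\nu$, where $\zeta_\bd=\lambda+\rho(\mf u)+\rho(\mf l)$.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:B}
Every irreducible unitary representation in the support of $L^2(G/H)$ is a direct summand of $I(\bd,\nu)$ for a datum $\bd$ and an imaginary $\nu$.
\end{thm}

Neither sphericity of $G/H$ nor regularity of the infinitesimal character is assumed, and no classification of the pairs $(G,H)$ is used.
For spherical spaces the conclusion has the shape predicted by Sakellaridis and Venkatesh~\cite{SV}.
We do not determine which of the summands actually occur.
We also do not treat non-reductive unimodular subgroups, which are allowed in~\cite{HO}.

The quantizations in~\cite{HO} correspond to strict inequality in \eqref{eq:fair}.
The following example shows that they are not enough.
Let $G=U(3,2)$ and $H=U(2,2)$.
Then
\[
	X=\{(z',z'')\in\C^3\times\C^2\mid |z'|^2-|z''|^2=1\},\qquad
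	\mf l_X=\mf{gl}_1\oplus\mf{gl}_1\oplus\mf{gl}_3 .
\]
The discrete series of such spaces is studied in~\cite{Ko92}.
For $m\ge3$ the function $\bar z_1^m|z'|^{-2m-4}$ is a Kelvin transform, so it is harmonic for the indefinite Laplacian.
Its bidegree is $(-m-2,-2)$.
It is square integrable on $X$, since the radial measure is $\cosh^5t\,\sinh^3t\,dt$ with $|z'|=\cosh t$.
By the Capelli identities, a harmonic function of bidegree $(k_1,k_2)$ has infinitesimal character $\pm(k_1+2,1,0,-1,-k_2-2)$, the sign depending on conventions.
Hence $L^2(X)$ contains a representation with infinitesimal character $\pm(m,1,0,0,-1)$.

On the other hand, the quantizations in~\cite{HO} have infinitesimal characters $(a,b,c+1,c,c-1)$, where either $a,b,c$ are distinct integers or $b=\bar a$.
These conditions define a closed set which does not contain $\pm(m,1,0,0,-1)$.
The infinitesimal character is continuous on the unitary dual, so \cite[Question~2]{HO} as stated has a negative answer.

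The formulation of Section~\ref{sec:jacquet} follows Abe~\cite{Ab}, who builds on Kashiwara and Oshima~\cite{KO}.
He completes the module generated by the trivial $K$-type along a nilradical and writes its generator as a formal series applied to weight vectors.
This exhibits generalized Verma modules in the Jacquet module.
He then passes from regular to singular parameters by translation.

In Section~\ref{sec:jacquet} we carry out the first step for the trivial $H$-type at non-resonant parameters.
This tells us how an equivariant differential operator on $X$ can shift infinitesimal characters.
Section~\ref{sec:special} constructs operators which shift a given representation far away from the origin.
Section~\ref{sec:separation} shows that such a shift is visible in the Plancherel decomposition.
Section~\ref{sec:regular} treats regular parameters, and Section~\ref{sec:singular} translates back.

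\subsection*{Notations}
By restricting to $G^\circ$ and passing to a finite cover, we may assume in the proof of Theorem~\ref{thm:B} that $G$ and $H$ are connected and that the derived group of $G_\C$ is simply connected.
German letters denote complex Lie algebras, $K=G^\theta$, and $Z(\mf g)$ is the center of $U(\mf g)$.
Let $(\ ,\ )$ be the trace form of a faithful algebraic representation in which $G$ is stable under adjoints.
A finite-dimensional module always means an algebraic representation of $G_\C$.

Let $\mf j$ be a Cartan subalgebra, $\Delta$ its root system, $W$ the Weyl group and $\mc P$ the character lattice.
Put $\mf j_\R^*=\mc P\otimes\R$.
The form is rational and positive definite on $\mf j_\R^*$, and $\re$, $\im$ refer to this real form.
Other Cartan subalgebras are identified with $\mf j$ by inner automorphisms.
We identify $Z(\mf g)$ with $\C[\mf j^*]^W$.
A \emph{parameter} of a module is a point of the $W$-orbit which is its infinitesimal character.
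For a subspace $\mf b\subset\mf j^*_\R$ we write $x_{\mf b}$ for the orthogonal projection of $x$ to $\mf b$.

Three commuting copies of $Z(\mf g)$ act on a tensor product $U\otimes F_1\otimes F_2$, through $U$, through $U\otimes F_1$ and through the whole product.
We write $\pr_{\Lambda_2,\Lambda_3}$ for the projection to a joint generalized eigenspace of the last two.
The letter $C$ denotes constants which may change from line to line.

\section{The Jacquet module for the trivial $H$-type}\label{sec:jacquet}
We use the local structure theorem (\cite{BLV}, \cite[\S\S2--3]{Knop}) for the affine variety $X_\C=G_\C/H_\C$.
It gives a parabolic subgroup $L_X\overline N$ of $G_\C$ and a smooth $L_X$-stable subvariety $Y\subset X_\C$ with the following properties.
\begin{itemize}
\item The map $\overline N\times Y\to X_\C$ is an open embedding.
\item $L_X$ acts on $Y$ through a free action of a quotient torus $A_X$.
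\item The stabilizer of $\mf a_X^*$ in $\mf g$ is $\mf l_X$.
\end{itemize}
By \cite[Corollary~3.3]{Knop} this is the Levi subalgebra of the introduction.
After a conjugation, $Y$ contains the base point.
Take $\mf j\subset\mf l_X$, and positive roots for which the roots of $\nb$ are negative.
Let $\Delta_X$ be the root system of $\mf l_X$.

The kernel of $\mf l_X\to\mf a_X$ lies in $\mf h$ and acts on $\mf g/\mf h$ with trace $-2(\rho-\rho_0)$.
This trace is zero, so $\rho-\rho_0\in\mf a_X^*$.
Put
\[
	\Xi=\rho+\mf a_X^*=\rho_0+\mf a_X^* .
\]
The point of $\Xi$ nearest to the origin is $\rho_0$.

\begin{defn}
Put $U_X=U(\mf g)/U(\mf g)\mf h$.
For a $U(\nb)$-module $U$ put $\widehat J(U)=\varprojlim_k U/\nb^kU$, and let $\widehat{\mc E}(\nb)=\widehat J(U(\nb))$.
\end{defn}

The module $U_X$ is the space of distributions supported at the base point of $X_\C$.
Therefore
\[
	U_X=U(\nb)\otimes U_Y,\qquad U_X/\nb U_X\simeq U_Y,
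\]
where $U_Y$ is the corresponding space for $Y$.
The algebra $\mf l_X$ acts on $U_Y$ through $\mf a_X$, and $U_Y$ is free over $U(\mf a_X)$.

For $\xi\in\Xi$ let $M(\xi)=U(\nb)v_\xi$ be the generalized Verma module induced from the character $\xi-\rho$ of $\mf l_X$.
We call $\xi$ \emph{generic} if it lies on no proper rational affine subspace of $\Xi$.
For generic $\xi$, an element $w\in W$ with $w\xi-\xi\in\mc P$ fixes $\mf a_X^*$, so it lies in the Weyl group of $\mf l_X$.
Hence $M(\xi)$ is irreducible.

\begin{thm}\label{thm:jacquet}
\begin{enumerate}
\item For every $\xi\in\Xi$ the module $U_X$ has a nonzero quotient with infinitesimal character $\xi$.
\item Let $\xi$ be generic and $f\in\Hom_{\mf l_X}(U_Y,\C_{\xi-\rho})$.
There is a $\mf g$-homomorphism
\[
	b_f\colon U_X\to\widehat J(M(\xi))=\widehat{\mc E}(\nb)v_\xi
\]
such that $b_f(p)\equiv f(p)v_\xi$ modulo $\nb\widehat{\mc E}(\nb)v_\xi$ for $p\in U_Y$.
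\item The intersection of the kernels of the maps in (2) is zero.
\end{enumerate}
\end{thm}
\begin{proof}
For every $\xi\in\Xi$ there is a nonzero $f$.
By Frobenius reciprocity it gives a nonzero map from $U_X$ to $\Hom_{\mf l_X\oplus\nb}(U(\mf g),\C_{\xi-\rho})$, which has infinitesimal character $\xi$.
This proves (1).

Grade by a central element of $\mf l_X$ which is negative on $\nb$.
The coinduced module is the product of its homogeneous parts, and these have the same finite dimensions as those of $M(\xi)$.
If $M(\xi)$ is irreducible, its canonical map to the coinduced module is injective.
The coinduced module is then $\widehat J(M(\xi))$, and (2) follows.

Let $p=\sum_iu_i\otimes p_i$ with $u_i\in U(\nb)$ homogeneous and linearly independent, and $p_i\ne0$.
Let $I$ be the set of $i$ for which the degree of $u_i$ is largest.
Since $U_Y$ is free over $U(\mf a_X)$ and generic points are Zariski dense, some $f$ as in (2) has $f(p_i)\ne0$ for an $i\in I$.
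Then $\sum_{i\in I}f(p_i)u_iv_\xi$ is a nonzero homogeneous component of $b_f(p)$.
\end{proof}

\begin{cor}\label{cor:center}
\begin{enumerate}
\item An element of $Z(\mf g)$ lies in $U(\mf g)\mf h$ if and only if it vanishes on $\Xi$.
In particular, a nonzero $\mf h$-fixed generalized eigenvector of $Z(\mf g)$ has a parameter in $\Xi$.
\item Let $V$ be a module with infinitesimal character $\zeta$ which is killed by $\Ann U_X$.
Every generalized infinitesimal character in $V\otimes F$ has the form $\xi+\kappa$, where $\xi\in\Xi\cap W\zeta$ and $\kappa$ is an $\mf l_X$-dominant weight of $F$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) is immediate from the theorem.

For (2), note that $M(\xi)\otimes F$ has a filtration of length at most $\dim F$ whose quotients have infinitesimal characters $\xi+\kappa$, with $\kappa$ an $\mf l_X$-dominant weight of $F$.
Let $z\in Z(\mf g)^{\otimes2}$ vanish at $(\xi,\xi+\kappa)$ for all $\xi\in\Xi$ and all such $\kappa$.
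By the theorem $z^{\dim F}$ kills $U_X\otimes F$.
It acts through a matrix with entries in $U(\mf g)$, and these entries lie in $\Ann U_X$.
So it kills $V\otimes F$, which proves (2).
\end{proof}

\begin{defn}
A \emph{branch} for $(F_1,F_2)$ is a triple $(\Xi',\kappa_1,\kappa)$, where $\Xi'$ is a $W$-conjugate of $\Xi$, $\kappa_1$ is a weight of $F_1$, $\kappa-\kappa_1$ is a weight of $F_2$, and $\Xi'+\kappa=\Xi'$.
The points of the branch are
\[
	(\zeta,\zeta+\kappa_1,\zeta+\kappa)\in\mf j^*\times\mf j^*/W\times\mf j^*/W\qquad(\zeta\in\Xi').
\]
\end{defn}

\begin{prop}\label{prop:branch}
If $z\in Z(\mf g)^{\otimes3}$ vanishes on all branches, then a power of $z$ kills $(U_X\otimes F_1\otimes F_2)^{\mf h}$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:jacquet} we may replace $U_X$ by $\widehat J(M(\xi))$ with $\xi$ generic.
The tensor product then has a filtration of length at most $\dim F_1\otimes F_2$, on whose quotients the three centers act by characters $(\xi,\xi+\kappa_1,\xi+\kappa)$.
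Here $\kappa_1$ and $\kappa-\kappa_1$ are weights of $F_1$ and $F_2$, and $\kappa$ is $\mf l_X$-dominant.

Suppose that an $\mf h$-fixed vector has a nonzero component for such a character.
By Corollary~\ref{cor:center}, $\xi+\kappa\in w\Xi$ for some $w$.
Since $\xi$ is generic, $\Xi+\kappa=w\Xi$.
Comparing distances from the origin gives $|\rho_0+\kappa'|=|\rho_0|$, where $\kappa'$ is the component of $\kappa$ orthogonal to $\mf a_X^*$.
As $(\rho_0,\kappa')=(\rho_0,\kappa)\ge0$, we get $\kappa'=0$.
So the character is a point of a branch.
\end{proof}

\section{Construction of invariant vectors}\label{sec:special}
Let $\Lambda\in\mf j^*$ and $x=\re\Lambda$.
We say that $\mu\in\mc P$ is \emph{adapted} to $\Lambda$ if every closed Weyl chamber containing $x$ contains $\mu$.
For each $n$ there is an adapted $\mu$ with $|\mu-nx|\le C$.
For adapted $\mu$, the weights $\Lambda$ and $\Lambda+\mu$ are dominant for the same positive system and have the same stabilizer.
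Hence translation from $\Lambda$ to $\Lambda+\mu$ is an equivalence of categories~\cite[Theorem~4.1]{BG}.
The next lemma is a variant of \cite[Lemma~7.2.18]{Vo81}.

\begin{lem}\label{lem:weight}
Let $\mu$ be adapted to $\Lambda$ and $\kappa$ a weight of $F_\mu$.
If $\Lambda+\kappa\in W(\Lambda+\mu)$ or $\Lambda+\mu-\kappa\in W\Lambda$, then $\kappa=\mu$.
\end{lem}
\begin{proof}
We have $|\kappa|\le|\mu|$ and $(x,\kappa)\le(x,\mu)$.
In the first case $|x+\kappa|=|x+\mu|$, so both are equalities.
Then $\kappa$ is conjugate to $\mu$ under the stabilizer of $x$, which fixes $\mu$.
In the second case $w\Lambda+\kappa=\Lambda+\mu$ for some $w$, and the first case gives $\kappa=w\mu$.
Then $w$ fixes $x+\mu$, hence also $\mu$.
\end{proof}

We now adapt Vogan's lowest $K$-type argument~\cite{Vo79}, which was extended to reductive subalgebras in~\cite{PZ}.
The distance to a zonotope is used in a similar way in~\cite{SVdB}, and \eqref{eq:rho} below is related to inequalities in~\cite{BK,PV}.

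Write $\mf g=\mf h\oplus\mf r$ with $\mf r=\mf h^\perp$.
Let $\mf t$ be a Cartan subalgebra of $\mf h$, with a positive system and half sum $\rho_{\mf h}$.
We identify $\mf t$ with $\mf t^*$ and regard it as a subspace of $\mf j^*$.
Let $\gamma_j$ be the weights of $\mf r$, with multiplicities; they are symmetric under $-1$.
Put
\[
	\mc Z=\Bigl\{\sum_jt_j\gamma_j\Bigm| -\tfrac14\le t_j\le\tfrac14\Bigr\},\qquad
	\rho_{\mf r}(\beta)=\max_{z\in\mc Z}(z,\beta)=\frac12\sum_{(\gamma_j,\beta)>0}(\gamma_j,\beta).
\]
For a dominant weight $\tau$ of $H_\C$ let $\delta(\tau)$ be the distance from $\tau+\rho_{\mf h}$ to $\mc Z$.
For a nonzero $(\mf g,H_\C)$-module $E$ let $\delta(E)$ be the minimum of $\delta(\tau)$ over its $H_\C$-types.

For a real dominant $\beta\in\mf t^*$ let $\mf n_\beta=\mf n'\oplus\mf n''\subset\mf h\oplus\mf r$ be the sum of the positive eigenspaces of $\ad\beta$.
Put $s=\dim\mf n'$ and $\rho_\beta=(\rho_{\mf h},\beta)+\rho_{\mf r}(\beta)$.
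Suppose that $E$ has generalized infinitesimal character $\Lambda$.
By the Casselman--Osborne theorem~\cite[Chapter~VII]{KV}, the centralizer $\mf g^\beta$ acts on $H_*(\mf n_\beta,E)$ with generalized infinitesimal characters $w\Lambda+\rho(\mf n_\beta)$.
The corresponding eigenvalues of $\beta$ are $(w\Lambda,\beta)+\rho_\beta$.

\begin{lem}\label{lem:lowest}
Let $e\in E$ be a highest weight vector of an $H_\C$-type $\tau$ with $\delta(\tau)=\delta(E)>0$.
Let $z$ be the point of $\mc Z$ nearest to $\tau+\rho_{\mf h}$, and put $\beta=\tau+\rho_{\mf h}-z$.
Then $\beta$ is dominant, and $\bigwedge^s\mf n'\otimes e$ has nonzero image in $H_s(\mf n_\beta,E)$.
The eigenvalue of $\beta$ on it is $|\beta|^2+\rho_\beta$.
\end{lem}
\begin{proof}
The point $z$ maximizes $(\cdot,\beta)$ on $\mc Z$, which is stable under the Weyl group of $\mf h$.
If a positive root $\alpha$ of $\mf h$ had $(\beta,\alpha)<0$, we would get $(z,\alpha)\le0$ and $(\tau+\rho_{\mf h},\alpha)<0$.
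So $\beta$ is dominant.
The eigenvalue is $(\tau+2\rho_{\mf h},\beta)=|\beta|^2+\rho_\beta$.

The Hochschild--Serre spectral sequence for the subalgebra $\mf n'$ is $\mf h^\beta$-equivariant, and
\[
	E^1_{a,b}=H_b\Bigl(\mf n',\textstyle\bigwedge^a\mf n''\otimes E\Bigr).
\]
Our cycle is a nonzero highest weight vector of weight $\tau+2\rho(\mf n')$ in $E^1_{0,s}$.
If it dies, this highest weight occurs in some $E^1_{a,b}$ with $a>0$.
By Kostant's theorem we then have
\[
	w(\tau'+\rho_{\mf h})=\tau+\rho_{\mf h}-\gamma=\beta+(z-\gamma)
\]
for an $H_\C$-type $\tau'$ of $E$, an element $w$ of the Weyl group of $\mf h$, and a weight $\gamma$ of $\bigwedge^a\mf n''$.

In an expression $z=\sum t_j\gamma_j$ we must have $t_j=\pm\frac14$ when $\pm(\gamma_j,\beta)>0$.
Hence $z-(1-\varepsilon)\gamma\in\mc Z$ for $0\le\varepsilon\le1$.
Since $(\gamma,\beta)>0$, this gives $\delta(\tau')\le|\beta-\varepsilon\gamma|<|\beta|$ for small $\varepsilon>0$, a contradiction.
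\end{proof}

\begin{cor}
For every real dominant $\beta\in\mf t^*$,
\begin{equation}\label{eq:rho}
	(\rho_{\mf h},\beta)-\rho_{\mf r}(\beta)\le|\rho_0|\,|\beta| .
\end{equation}
\end{cor}
\begin{proof}
By Theorem~\ref{thm:jacquet}\,(1) there is a nonzero $(\mf g,H_\C)$-module $E$ with infinitesimal character $\rho_0$.
Lemma~\ref{lem:lowest} and the Casselman--Osborne theorem give $\delta(E)\le|\rho_0|$.
So some $\tau$ has $\delta(\tau)\le|\rho_0|$, whence
$(\tau+\rho_{\mf h},\beta)-\rho_{\mf r}(\beta)\le|\rho_0||\beta|$.
The same holds for the dual type $\tau^*$, because $\delta(\tau^*)=\delta(\tau)$.
Add the two inequalities and use $(\tau+\tau^*,\beta)\ge0$.
\end{proof}

\begin{lem}\label{lem:universal}
The eigenvalues of $\beta$ on $H_*(\mf n_\beta,U_X)$ are at most $2(\rho_{\mf h},\beta)$.
\end{lem}
\begin{proof}
Filter the chain complex by the number of factors from $\mf n''$ plus the Poincar\'e--Birkhoff--Witt degree in $U_X$.
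The graded complex is the chain complex of $\mf n'$ with coefficients in the Koszul complex $\bigwedge\mf n''\otimes S(\mf r)$.
Its homology is $H_*(\mf n',S(\mf r/\mf n''))$, and $\beta$ has no positive eigenvalue on $\mf r/\mf n''$.
\end{proof}

\begin{prop}\label{prop:scaling}
Let $E$ be a nonzero quotient of $U_X$ with infinitesimal character $\Lambda$.
Let $\mu$ be adapted to $\Lambda$ with $|\mu-nx|\le C$, and put $E'=\pr_{\Lambda+\mu}(E\otimes F_\mu)$.
Then $E'\ne0$ and $\delta(E')\le n|\rho_0|+C$.
\end{prop}
\begin{proof}
We have $E'\neq0$ because the translation is an equivalence.
We may assume $\delta(E')>0$.
Apply Lemma~\ref{lem:lowest} to $E'$, and put $c_1=|\beta|^2+\rho_\beta$ and $c_0=2(\rho_{\mf h},\beta)$.
The vector $e$ lifts to a highest weight vector of $U_X\otimes F_\mu$.
So its class comes from the $c_1$-eigenspace of $H_s(\mf n_\beta,U_X\otimes F_\mu)$.

Let $F'\subset F_\mu$ be the sum of the eigenspaces of $\beta$ with eigenvalue at least $c_1-c_0$.
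By Lemma~\ref{lem:universal}, $c_1$ is not an eigenvalue on $H_s(\mf n_\beta,U_X\otimes F_\mu/F')$.
Therefore the map
\[
	H_s(\mf n_\beta,E\otimes F')\to H_s(\mf n_\beta,E')
\]
is nonzero on the $c_1$-eigenspace.

The generalized infinitesimal characters of $\mf g^\beta$ on the left are $w\Lambda+\kappa+\rho(\mf n_\beta)$, with $\kappa$ a weight of $F'$.
One of them, with eigenvalue $c_1$, occurs on the right.
For it Lemma~\ref{lem:weight} gives $\kappa=w\mu$.
Thus $(w(\Lambda+\mu),\beta)=|\beta|^2$ and $(w\mu,\beta)\ge c_1-c_0$.
Subtracting and using \eqref{eq:rho}, we get
\[
	(wx,\beta)\le c_0-\rho_\beta\le|\rho_0||\beta| .
\]
Hence $|\beta|^2\le(n+1)(wx,\beta)+C|\beta|\le((n+1)|\rho_0|+C)|\beta|$.
\end{proof}

\begin{lem}\label{lem:contain}
Every $H_\C$-type $\tau$ occurs in a finite-dimensional module $F$ with $|F|\le|\tau|+C$.
\end{lem}
\begin{proof}
Choose $k>0$ such that $k$ times the character lattice of $H_\C$ lies in $\mc P$.
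Write $\tau=k\tau_1+\tau_2$ with $\tau_1,\tau_2$ dominant and $\tau_2$ in a fixed finite set.
The vector of weight $k\tau_1$ in $F_{k\tau_1}$ is a highest weight vector for $\mf h$.
Tensor $F_{k\tau_1}$ with a fixed module containing $\tau_2$.
\end{proof}

Let $F_*$ be the direct sum of a set of fundamental representations of $G_\C$ and their duals.
Fix $d$ such that $d>1+|\langle\rho_0,\alpha^\vee\rangle|+|\langle\kappa,\alpha^\vee\rangle|$ for all $\alpha\in\Delta$ and all weights $\kappa$ of $F_*$.
Call a root $\alpha$ \emph{small} for $\zeta$ if $|\langle\zeta,\alpha^\vee\rangle|<d$.
Call $\zeta$ \emph{very regular} if at most $\#\Delta_X$ roots are small for it.
For $\zeta\in\Xi$ this means that the small roots are exactly those in $\Delta_X$.

\begin{lem}\label{lem:generic}
Let $\eta\ne0$ be an $\mf h$-fixed eigenvector of $Z(\mf g)$ in a $\mf g$-module.
There are $F$ with $|F|\le C$ and $v\in F^{\mf h}$ such that $\eta\otimes v$ has a nonzero component with very regular parameter.
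\end{lem}
\begin{proof}
Let $\zeta_1$ be a parameter of $\eta$.
Let $f$ be the monic polynomial with simple zeros at the numbers of modulus less than $d$ which are congruent modulo $\Z$ to $0$ or to some $\langle\zeta_1,\alpha^\vee\rangle$.
Let $z\in Z(\mf g)$ be the elementary symmetric function of degree $\#\Delta-\#\Delta_X$ in the $f(\alpha^\vee)$, $\alpha\in\Delta$.
It has bounded degree, and it vanishes at every point of $\zeta_1+\mc P$ which is not very regular.
On $\Xi$ it equals $\prod_{\alpha\notin\Delta_X}f(\alpha^\vee)$, which is not identically zero.
So $u=z^{\#W}$ is not in $U(\mf g)\mf h$.

The element $u$ kills every component of $\eta\otimes v$ which is not very regular.
Indeed, by Duflo's theorem on annihilators of Verma modules~\cite{Ja}, it suffices to check this for the tensor product of a Verma module with $F$.
Each component of that product has a filtration with at most $\#W$ quotients, which are direct sums of Verma modules.

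Choose a vector $e$ in a finite-dimensional module $F_0$ whose stabilizer in $\mf g$ is $\mf h$.
Let $r\le C$ be the degree of $u$ modulo $U(\mf g)\mf h$, and $\bar u\in S^r(\mf g/\mf h)$ its symbol.
For $I\subset\{1,\dots,r\}$ let $u_I$ denote $u$ acting on $\eta$ and on the factors of $e^{\otimes r}$ indexed by $I$.
In
\[
	\sum_I(-1)^{r-\#I}u_I(\eta\otimes e^{\otimes r})
\]
only the terms in which every factor $e$ is differentiated survive.
The sum is therefore a nonzero multiple of $\eta\otimes\bar u$, where $S^r(\mf g/\mf h)$ is embedded in $F_0^{\otimes r}$ by $Y\mapsto Ye$.
Hence $u(\eta\otimes e^{\otimes j})\ne0$ for some $j\le r$.
Take $v=e^{\otimes j}$.
\end{proof}

An $\mf h$-fixed vector $\eta\in E$ defines a map $U_X\to E$.
We write $D\eta$ for the image of $D\in U_X\otimes F_1\otimes F_2$ in $E\otimes F_1\otimes F_2$.

\begin{thm}\label{thm:special}
Let $\eta\ne0$ be an $\mf h$-fixed vector with infinitesimal character $\Lambda$, and $x=\re\Lambda$.
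For each $n\ge1$ there are an adapted weight $\mu$, a module $F$, a very regular $\Lambda'$ and $D\in(U_X\otimes F_\mu\otimes F)^{\mf h}$ such that
\[
	|\mu-nx|\le C,\qquad|F|\le n|\rho_0|+C,\qquad\pr_{\Lambda+\mu,\Lambda'}D\eta\ne0 .
\]
Moreover, if $(\Xi',\kappa_1,\kappa)$ is a branch for $(F_\mu,F)$ through $(\Lambda,\Lambda+\mu,\Lambda')$, and $\mf b\subset\mf j^*_\R$ is a subspace parallel to $\Xi'$, then
\begin{equation}\label{eq:shift}
	|\kappa_{\mf b}-nx_{\mf b}|\le C\sqrt n .
\end{equation}
The constants depend only on $G$ and $H$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{prop:scaling} to $E=U(\mf g)\eta$.
The module $E'$ has an $H_\C$-type of norm at most $n|\rho_0|+C$.
Lemma~\ref{lem:contain}, applied to the dual type, gives a nonzero $\mf h$-fixed vector in some $E'\otimes F$ with $|F|\le n|\rho_0|+C$.
We may take it to be an eigenvector of $Z(\mf g)$, and then enlarge $F$ by Lemma~\ref{lem:generic}.
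The resulting vector lifts to $D$, since $H_\C$ is reductive.

For a branch as in the statement, $\kappa_1=\mu$ by Lemma~\ref{lem:weight}.
Hence $|\kappa-nx|\le n|\rho_0|+C$.
Write $x=\rho'+x'$, where $x'$ is parallel to $\Xi'$ and $\rho'$ is orthogonal to it.
Then $|\rho'|=|\rho_0|$.
Since $\kappa$ is parallel to $\Xi'$,
\[
	|\kappa-nx'|^2+n^2|\rho_0|^2\le(n|\rho_0|+C)^2 .
\]
This gives \eqref{eq:shift}.
\end{proof}

\section{Separation of exponents}\label{sec:separation}
We use two standard facts about an irreducible unitary representation $\sigma$ of $G$ (see~\cite{Kn}).
The first follows from the Langlands classification and the boundedness of matrix coefficients.
The second holds because $\sigma$ is Hermitian.
\begin{enumerate}
\item[(U1)] Some parameter of $\sigma$ is $\zeta_M+\nu$, where $MAN$ is a parabolic subgroup, $\zeta_M$ is a parameter of a discrete series of $M$, $\nu\in\mf a^*$ and $|\re\nu|\le C$.
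If $\sigma$ contains a given $K$-type, then $\zeta_M$ lies in a finite set.
\item[(U2)] There is a finite set of isometries of $\mf j^*_\R$ such that, for each parameter $\zeta$ of each $\sigma$, one of them fixes $\re\zeta$ and sends $\im\zeta$ to $-\im\zeta$.
\end{enumerate}

Let $\mc V$ be a finite $W$-stable set of rational subspaces of $\mf j_\R^*$, closed under intersection.
We require it to contain $\mf j_\R^*$, the root hyperplanes, and the real forms of $\mf a_X^*$ and of the spaces $\mf a^*$ in (U1).
Choose $N_0$ such that $N_0^{-1}\mc P$ contains $\rho$ and all $\zeta_M$.
Let $N_1$ be a sufficiently divisible integer.

A \emph{flat} is an affine subspace $\mc A=v+\mf b_\C$, where $\mf b\in\mc V$ has codimension $k$ and $v\in(N_0N_1^k)^{-1}\mc P$.
We call $\mf b$ its direction, and write $x_{\mc A}$ for its point nearest to the origin.
The choice of $N_1$ ensures the following.
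\begin{enumerate}
\item[(F1)] A nonempty intersection of flats is a flat.
\item[(F2)] If $\mf b'\in\mc V$ lies in the direction of $\mc A$, then $x_{\mc A}+\mf b'_\C$ is a flat.
\end{enumerate}
Indeed, when one of these operations produces a new subspace, it raises the codimension and multiplies denominators by an integer depending only on $\mc V$.

The flats are permuted by $W\ltimes\mc P$, and $\Xi$ is one of them.
Only finitely many meet a region $|\re\zeta|\le R$.
Let $\mc A(\zeta)$ be the smallest flat containing $\zeta$.
By (U1), every parameter of a unitary representation satisfies
\begin{equation}\label{eq:bounded}
	|\re\zeta-x_{\mc A(\zeta)}|\le C .
\end{equation}
We call $\zeta$ \emph{centered} if $\re\zeta=x_{\mc A(\zeta)}$.

Write $L^2(X)=\int^\oplus\sigma_y\,dy$ with $\sigma_y$ irreducible, and let $\zeta_y$ be a parameter of $\sigma_y$.
By~\cite{Be}, almost every $\sigma_y$ has a nonzero $H$-fixed distribution vector $\eta_y$ such that the component of $\phi\in C_c^\infty(X)$ is
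\[
	\phi_y=\int_X\phi(g)\,g\eta_y\,dg .
\]
In particular, $\sigma_y$ is killed by $\Ann U_X$.

Let $D=\sum u_i\otimes e_i\in(U_X\otimes F_1\otimes F_2)^{\mf h}$.
The formula $f\mapsto\sum(R(u_i)f)(g)\,ge_i$, with $R$ the right derivative, defines an algebraic differential operator on $X$.
Its transpose is an equivariant operator $\bD$ from functions to $F_1\otimes F_2$-valued functions, and
\begin{equation}\label{eq:D}
	(\bD\phi)_y=\int_X\phi(g)\,g(D\eta_y)\,dg\ \in\ \sigma_y\otimes F_1\otimes F_2 .
\end{equation}
Since $X_\C$ is affine and homogeneous, the entries of $\bD$ and of its formal adjoint $\bD^*$ lie in $\C[X_\C]U(\mf g)$.
They preserve the space $\mc S$ of smooth $\phi$ with $\C[X_\C]U(\mf g)\phi\subset L^2(X)$, and they are adjoint on it.

Let $\Omega$ be the Casimir element.
On each $K$-type it differs from the Laplacian of $G$ by a scalar.
The heat kernel of $G$ has finite exponential moments of all orders~\cite{Ne}.
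Convolution with it therefore defines $e^\Omega\phi\in\mc S$ for $K$-finite $\phi\in C_c^\infty(X)$.
On $\sigma_y$ the operator $e^\Omega$ is the scalar $\exp(|\re\zeta_y|^2-|\im\zeta_y|^2-|\rho|^2)$.

Now fix a flat $\mc A$ and a point $x_0\in\mf j^*_\R$ which satisfy the following condition.
\begin{enumerate}
\item[$(*)$] For almost every $y$, each parameter $\zeta$ of $\sigma_y$ with $\mc A(\zeta)\supset\mc A$ has $|\re\zeta|\le|x_0|$.
\end{enumerate}
Put $\ell(\zeta)=(\zeta,x_0)$.
If $\zeta$ is as in $(*)$ and $\re\ell(\zeta)$ is close to $|x_0|^2$, then $\re\zeta$ is close to $x_0$.
The isometry in (U2) then fixes $x_0$, so $\ell(\zeta)$ is real.
Hence we can fix $c<|x_0|^2$ such that
\begin{equation}\label{eq:whisker}
	\ell(\zeta)\in\{s\in\C\mid\re s\le c\}\cup(c,|x_0|^2]\quad\text{for all $\zeta$ as in $(*)$.}
\end{equation}
Call a point $\zeta\in\mf j^*$ \emph{leading} if $\mc A(\zeta)\supset\mc A$ and $\re\ell(\zeta)>c$.

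Let $R(\mf g,K)$ be the Hecke algebra~\cite[Chapter~I]{KV}, and $\mc C$ a set of branches for $(F_1,F_2)$.
Consider those $y$ for which $\sigma_y$ has a parameter $\zeta+\kappa$, with $(\Xi',\kappa_1,\kappa)\in\mc C$ and $\zeta\in\Xi'$ leading.
Let $\mc I(\mc C)\subset R(\mf g,K)$ be the ideal of elements which kill $\sigma_y$ for almost every such $y$.

\begin{prop}\label{prop:separation}
The following holds for almost every $y$.
Let $\Lambda$ be a leading parameter of $\sigma_y$, and suppose that all branches through $(\Lambda,\Lambda_2,\Lambda_3)$ belong to $\mc C$.
Then $\mc I(\mc C)$ kills $\pr_{\Lambda_2,\Lambda_3}(\bD\phi_0)_y$ for all $D\in(U_X\otimes F_1\otimes F_2)^{\mf h}$ and all $K$-finite $\phi_0\in C_c^\infty(X)$.
\end{prop}
\begin{proof}
By countability and the continuity of \eqref{eq:D}, we may fix $D$, $\phi_0$ and $u\in\mc I(\mc C)$.
Put $\phi=e^\Omega u\phi_0$.
Put $\psi=(e^\Omega\otimes1)\psi_0$, where $\psi_0\in C_c^\infty(X)\otimes F_1\otimes F_2$ is $K$-finite.
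By (U1) there is $R$ such that $\phi_y$ and $(\bD\phi)_y$ vanish unless $|\re\zeta_y|\le R-|F_1|-|F_2|$.

Let $\mc O=\C[\mf j^*]\otimes Z(\mf g)\otimes Z(\mf g)$, and regard $\ell$ as an element of the first factor.
For $p\in\mc O$ let $p^\natural\in Z(\mf g)^{\otimes3}$ be the sum of its $W$-translates in the first variable.
We expand $\Theta(p)=\langle p^\natural\bD\phi,\psi\rangle$ in two ways:
\begin{equation}\label{eq:two}
	\Theta(p)=\int\sum_{w\in W}\bigl\langle p(w\zeta_y,\cdot,\cdot)(\bD\phi)_y,\psi_y\bigr\rangle\,dy=\int\Theta_y(p)\,dy,
\end{equation}
where $\Theta_y(p)=\langle\phi_y,((p^\natural\bD)^*\psi)_y\rangle$.

The functional $\Theta_y$ kills the ideal of $\mc O$ generated by the annihilator of $D$.
By the equivariance of $\bD$, it also kills the ideal generated by the maximal ideal of $\zeta_y$ in the third factor.
Let $\mc O_y$ be the quotient by these two ideals.
By Proposition~\ref{prop:branch}, the quotient by the first is finite over the third factor.
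So $\dim\mc O_y\le N$ for an integer $N$ independent of $y$.
The points of $\mc O_y$ are points $(\zeta,\zeta+\kappa_1,\zeta+\kappa)$ of branches with $\zeta+\kappa\in W\zeta_y$.

Let $\mc Y$ be the union of the branches outside $\mc C$ and of the sets $\mc B\times\mf j^*/W\times\mf j^*/W$, where $\mc B\not\supset\mc A$ is a flat meeting the region $|\re\zeta|\le R$.
This is a closed subvariety.
Let $p_0$ be one of finitely many generators of its ideal, $q\in\C[\mf j^*]$ a monomial, and $p=qp_0^N$.

Let $c_j$ be the eigenvalues of $\ell$ on $p\,\mc O_y$.
They are values of $\ell$ at points of $\mc O_y$ outside $\mc Y$.
Newton's interpolation formula gives, for $t\in\C$,
\begin{equation}\label{eq:newton}
	|\Theta_y(pe^{t\ell})|\le C(1+|t|)^N(1+|\zeta_y|)^N\max_j|e^{tc_j}|\sum_{k<N}|\Theta_y(p\ell^k)| .
\end{equation}
On the support of either integrand in \eqref{eq:two}, $\re\zeta_y$ is bounded.
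The vectors $\phi_y$ and $\psi_y$ contain the factor $\exp(-|\im\zeta_y|^2)$.
Hence both integrals, with $pe^{t\ell}$ in place of $p$, converge to entire functions of $t$.
These have the same Taylor coefficients, so they are equal.

Suppose that $\phi_y\ne0$ and $\re c_j>c$.
Then $c_j=\ell(\zeta)$ for a leading $\zeta$ on a branch in $\mc C$, and $\zeta+\kappa$ is a parameter of $\sigma_y$.
Since $u\in\mc I(\mc C)$, such $y$ form a null set.
By \eqref{eq:newton}, the second integral is $O(t^Ne^{ct})$ as $t\to+\infty$.

In the first integral only terms with $\mc A(w\zeta_y)\supset\mc A$ survive.
So it equals $\int e^{ts}dm(s)$ for a finite complex measure $m$ on the set in \eqref{eq:whisker}.
The half plane contributes $O(e^{ct})$.
Therefore
\[
	g(t)=\int_{(c,|x_0|^2]}e^{t(s-c)}\,dm(s)
\]
has polynomial growth on the positive real axis.
It is entire of exponential type and bounded for $\re t\le0$.
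By the Phragm\'en--Lindel\"of theorem it is a polynomial, and it is zero because it tends to $0$ as $t\to-\infty$.

Thus $g(0)=0$ for every $\psi_0$.
The $\psi_0$ are dense in $L^2(X)\otimes F_1\otimes F_2$, and $p$ does not depend on them.
So for almost every $y$ we have
\[
	\sum_{w:\ w\zeta_y\text{ leading}}q(w\zeta_y)\,p_0(w\zeta_y,\cdot,\cdot)^N(\bD\phi)_y=0
\]
for all $q$ and $p_0$.
Varying $q$, we get $p_0(\Lambda,\cdot,\cdot)^N(\bD\phi)_y=0$ for each leading parameter $\Lambda$.

The point $(\Lambda,\Lambda_2,\Lambda_3)$ lies outside $\mc Y$, so some $p_0$ is nonzero there.
Hence $\pr_{\Lambda_2,\Lambda_3}(\bD\phi)_y=0$.
Finally $(\bD\phi)_y=e^\Omega u(\bD\phi_0)_y$ for the diagonal action, and $e^\Omega$ is invertible on $K$-finite vectors.
\end{proof}

From now on we identify representations with their Harish-Chandra modules.

\begin{cor}\label{cor:transfer}
Assume $(*)$.
The following holds for almost every $y$, every leading parameter $\Lambda$ of $\sigma_y$ and every $n$.
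Let $\mu,F,\Lambda'$ be given by Theorem~\ref{thm:special} for $\eta_y$, and let $\mc C$ be the set of branches through $(\Lambda,\Lambda+\mu,\Lambda')$.
Then $\pr_{\Lambda+\mu,\Lambda'}(\sigma_y\otimes F_\mu\otimes F)$ has an irreducible submodule $\sigma'$ which is killed by $\mc I(\mc C)$.
\end{cor}
\begin{proof}
There are countably many triples $(F_1,F_2,\mc C)$, so Proposition~\ref{prop:separation} holds for all of them outside one null set.
The vectors $\pr_{\Lambda+\mu,\Lambda'}(\bD\phi_0)_y$ form a submodule of a module of finite length.
It is nonzero by \eqref{eq:D}.
\end{proof}

Our first application is an integrality statement.
For the discrete series of real spherical spaces, such a result is proved by another method in~\cite{KKOS}.

\begin{lem}\label{lem:centered}
For almost every $y$ the parameters of $\sigma_y$ are centered.
\end{lem}
\begin{proof}
Suppose not.
Choose a flat $\mc A$ of maximal dimension such that, for a set of $y$ of positive measure, $\sigma_y$ has a non-centered parameter $\zeta$ with $\mc A(\zeta)=\mc A$.
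The essential range of $\re\zeta$, over all parameters with $\mc A(\zeta)=\mc A$, is compact by \eqref{eq:bounded}.
Let $x_0$ be a point of maximal norm in it.
Then $x_0\in\mc A$ and $x_0\ne x_{\mc A}$.
Condition $(*)$ holds, because almost all parameters on larger flats $\mc B$ are centered and $|x_{\mc B}|\le|x_{\mc A}|$.

For the direction $\mf b$ of any flat containing $\mc A$ we have $(x_0)_{\mf b}\ne0$.
Choose $y$ as in Corollary~\ref{cor:transfer} and a leading parameter $\Lambda$ of $\sigma_y$, with $x=\re\Lambda$ so close to $x_0$ that $(x_{\mf b},x_0)>0$ for all these $\mf b$.

Let $(\Xi',\kappa_1,\kappa)\in\mc C$.
Suppose that $\zeta\in\Xi'$ is leading and that $\zeta+\kappa$ is a parameter of a unitary representation.
Put $\mc B=\mc A(\zeta)\subset\Xi'$, with direction $\mf b$.
Then $\mc A(\zeta+\kappa)=\mc B+\kappa$, and \eqref{eq:bounded} gives $\re\zeta=x_{\mc B}-\kappa_{\mf b}+O(1)$.
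By \eqref{eq:shift},
\[
	\re\ell(\zeta)=-n(x_{\mf b},x_0)+O(\sqrt n),
\]
which is less than $c$ for large $n$.
So there is no such $\zeta$, and $\mc I(\mc C)=R(\mf g,K)$.
This contradicts $\sigma'\ne0$.
\end{proof}

\section{Structure of the spectrum (regular case)}\label{sec:regular}
The next proposition is a variant of \cite[Theorem~1.5]{HO} in which the imaginary part of the parameter may be small.

\begin{prop}\label{prop:regular}
Let $\sigma$ be an irreducible unitary representation killed by $\Ann U_X$.
Suppose that its parameter $\zeta$ is centered and that $\mc A(\zeta)$ contains a very regular point.
Then $\sigma$ is a summand of $I(\bd,\nu)$ for a datum $\bd$ and an imaginary $\nu$.
\end{prop}
\begin{proof}
By Corollary~\ref{cor:center} we may take $\zeta\in\Xi$, so that $\mc A(\zeta)\subset\Xi$.
If a root $\alpha$ is orthogonal to $\im\zeta$, then (F2) and the minimality of $\mc A(\zeta)$ show that $\alpha^\vee$ is constant on $\mc A(\zeta)$.
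Hence the small roots orthogonal to $\im\zeta$ are exactly those in $\Delta_X$.
This applies to every parameter in $\Xi$.
By Corollary~\ref{cor:center}\,(2) and the choice of $d$, all infinitesimal characters in $\sigma\otimes F_*$ are regular.

By \cite[Theorem~16.10]{Kn}, $\sigma$ is induced from $\sigma_M\otimes e^\nu\otimes1$ on a parabolic subgroup $P=MAN$.
Here $\nu$ is imaginary and $\sigma_M$ is unitary with real infinitesimal character.
By induction in stages we may assume that $MA$ is the centralizer of $\nu$.
Let $\sigma_0$ be an irreducible summand of $\sigma_M|_{M^\circ}$.
Its parameter $\zeta_0$ is conjugate to $\re\zeta$, and $|\langle\zeta_0,\alpha^\vee\rangle|\ge1$ for every root of $\mf m$.

By Salamanca-Riba's theorem~\cite{SR}, an irreducible unitary module with such a real infinitesimal character is an $A_{\mf q_1}(\lambda)$ with $\lambda$ dominant.
Thus $\zeta_0=\lambda+\rho(\mf m)$ on a fundamental Cartan subalgebra, and $\theta$ fixes $\lambda$ and $\zeta_0$.

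Let $\mf q=\mf l\oplus\mf u\subset\mf m$ be given as follows: the roots of $\mf l$ are the small ones, and the roots of $\mf u$ are the other positive ones.
This is the parabolic subalgebra defined by the conjugate of $\re\zeta-\rho_0$.
It is $\theta$-stable, it contains $\mf q_1$, and $\mf l\oplus\mf a$ is conjugate to $\mf l_X$.
By induction in stages, $\sigma_0$ is cohomologically induced from an irreducible unitary module $\pi_L$ of $L$, whose infinitesimal character on $[\mf l,\mf l]$ is $\rho(\mf l)$.

Suppose that $\pi_L$ is infinite-dimensional.
Then some simple root of $\mf l$ is outside its $\tau$-invariant, so its translation to that wall is nonzero~\cite{Ja}.
Thus $\pi_L\otimes F_*$ has a subquotient with singular infinitesimal character.
By the choice of $d$, all subquotients of $\pi_L\otimes F_*$ are in the good range.
There cohomological induction is exact and kills no nonzero module~\cite[Chapter~VIII]{KV}.
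It follows that $\sigma_0\otimes F_*$, and hence $\sigma\otimes F_*$, has a subquotient with singular infinitesimal character.
This is a contradiction.

So $\pi_L$ is the character $\lambda$, and $\sigma_0=A_{\mf q}(\lambda)$.
Then $\bd=(P,\mf q,\lambda)$ is a datum and $\sigma\subset I(\bd,\nu)$.
\end{proof}

\section{Structure of the spectrum (singular case)}\label{sec:singular}
Up to conjugacy, only finitely many data have $|\zeta_\bd|$ below a given bound.

\begin{lem}\label{lem:null}
Let $\mc I\subset R(\mf g,K)$ be the common annihilator of the modules $I(\bd,\nu)$, where $\bd$ runs over a finite set of data and $\nu\in\mf a^*$ is arbitrary.
An irreducible module $\sigma'$ killed by $\mc I$ is a subquotient of one of these modules.
\end{lem}
\begin{proof}
Let $e$ be the idempotent of a $K$-type of $\sigma'$.
In the compact picture the spaces $eI(\bd,\nu)$ form a polynomial family in $\nu$.
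The direct sum of these families is an $eR(\mf g,K)e$-module $\mc M$, finitely generated over $Z(\mf g)$, with annihilator $e\mc Ie$.
Hence $eR(\mf g,K)e/e\mc Ie$ embeds in some $\mc M^k$, and $e\sigma'$ is a subquotient of $\mc M^k$.

A maximal ideal $\mf z$ of $Z(\mf g)$ kills $\sigma'$.
By the Artin--Rees lemma, $e\sigma'$ is a composition factor of some $\mc M/\mf z^j\mc M$, hence of some $eI(\bd,\nu)$.
This suffices, since $e\sigma'$ determines $\sigma'$.
\end{proof}

\begin{lem}\label{lem:out}
For almost every $y$ and all large $n$ the following holds, with $\Lambda=\zeta_y$ and $\mu,F$ as in Theorem~\ref{thm:special}.
The module $\pr_{\Lambda+\mu}(\sigma_y\otimes F_\mu)\otimes F$ has an irreducible submodule $\sigma'$ which is a subquotient of some $I(\bd,\nu)$ with $|\re\nu|\le C\sqrt n$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:centered}, condition $(*)$ holds for each of the countably many pairs $(\mc A,x_{\mc A})$.
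Apply Corollary~\ref{cor:transfer} with $\mc A=\mc A(\Lambda)$ and $x_0=x=\re\Lambda$.

Consider a representation $\sigma_{y'}$ which enters the definition of $\mc I(\mc C)$.
It has a parameter $\zeta+\kappa$ with $\zeta$ leading, and we may assume that this parameter is centered.
Let $\mf b$ be the direction of $\mc B=\mc A(\zeta)$.
Since $\Lambda\in\mc B$, we have
\[
	\re(\zeta+\kappa)=(x+\kappa)-(x+\kappa)_{\mf b}.
\]
By \eqref{eq:shift}, $\re\ell(\zeta)=|x|^2-(n+1)|x_{\mf b}|^2+O(\sqrt n)$.
For large $n$ this exceeds $c$ only if $x_{\mf b}=0$.
In that case $|\kappa_{\mf b}|\le C\sqrt n$.

The flat $\mc B+\kappa$ contains the very regular point $\Lambda+\kappa\in W\Lambda'$.
By Proposition~\ref{prop:regular}, $\sigma_{y'}$ is contained in some $I(\bd,\nu')$ with $\nu'$ imaginary.
Here $|\zeta_\bd|=|\re(\zeta+\kappa)|$, so
\begin{equation}\label{eq:norm}
	0\le|\re\Lambda'|^2-|\zeta_\bd|^2\le Cn .
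\end{equation}

Thus $\mc I(\mc C)$ contains the ideal of Lemma~\ref{lem:null} for the data satisfying \eqref{eq:norm}.
So $\sigma'$ is a subquotient of $I(\bd,\nu)$ for such a datum and some $\nu$.
Its infinitesimal character is $\Lambda'$, whence $|\re\nu|^2=|\re\Lambda'|^2-|\zeta_\bd|^2\le Cn$.
\end{proof}

\begin{thm}\label{thm:main}
Every irreducible unitary representation in the support of $L^2(X)$ is a direct summand of $I(\bd,\nu)$ for a datum $\bd$ and an imaginary $\nu$.
\end{thm}
\begin{proof}
First let $\sigma=\sigma_y$ be as in Lemma~\ref{lem:out}.
Take $n$ large, and let $\bd=(P,\mf q,\lambda)$ and $\nu$ be given by that lemma.
Applying adjunction twice to the embedding of $\sigma'$, we see that $\sigma$ is a quotient of
\[
	\pr_{\Lambda+\mu}(\sigma'\otimes F^*)\otimes F_\mu^* .
\]

Let $\xi-\rho(\mf m)$ be the highest weight of an irreducible finite-dimensional representation of $LA$.
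Let $I[\xi]$ be the module obtained from this representation by the two inductions which define $I(\bd,\nu)$.
Thus $I(\bd,\nu)=I[\zeta_\bd+\nu]$.
Every composition factor of $I[\xi]\otimes F'$ occurs in some $I[\xi+\kappa]$, with $\kappa$ a weight of $F'$.
This follows from the tensor identity and the long exact sequences of cohomological induction~\cite[Chapter~VII]{KV}.

Apply this first to $F^*$ and then to $F_\mu^*$, and use Lemma~\ref{lem:weight} in the second step.
We obtain $w\in W$ such that $\sigma$ is a composition factor of $I[w\Lambda]$ and
\[
	|w(\Lambda+\mu)-\zeta_\bd-\nu|\le|F| .
\]
Write $w\re\Lambda=x_1+x_2$, where $x_1$ lies in the span of the roots of $\mf l$ and $x_2$ is orthogonal to them.
Taking real parts in the last inequality gives
\begin{equation}\label{eq:back}
	n^2|x_1|^2+\bigl|nx_2-\lambda-\rho(\mf u)-\re\nu\bigr|^2\le(n|\rho_0|+C)^2 .
\end{equation}

As $n$ varies, $(P,\mf q,x_1,x_2)$ takes finitely many values up to conjugacy.
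The weight $x_1$ is dominant, regular and integral for $\mf l$.
Hence $|x_1|\ge|\rho_0|$, with equality only for $x_1=\rho(\mf l)$.
For large $n$, \eqref{eq:back} forces equality, so $I[w\Lambda]$ is induced from a character.
It then gives
\[
	x_2=\frac{\lambda+\rho(\mf u)}n+O(n^{-1/2}).
\]

The first term on the right is fixed by $\theta$ and is nonnegative on the roots of $\mf u$.
These conditions define a closed cone, so for large $n$ the vector $x_2$ satisfies them too.
Hence the inducing character is unitary on $A$.
On $\mf l$ it differs from $\lambda$ by a real weight, so it equals $x_2-\rho(\mf u)$.
This is unitary, $\theta$-fixed and weakly fair.
Therefore $I[w\Lambda]=I(\bd',\nu')$ for a datum $\bd'$ and an imaginary $\nu'$.
This module is unitary, and $\sigma$ is a summand of it.

Now let $\pi$ be any point of the support, with parameter $\zeta$.
It is a limit of representations $\sigma_y$ for which the theorem has been proved.
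The infinitesimal character is continuous and the numbers $|\zeta_\bd|$ form a discrete set.
So we may assume that the data of these $\sigma_y$ satisfy $|\zeta_\bd|=|\re\zeta|$.
An element of $R(\mf g,K)$ which kills all these $\sigma_y$ also kills $\pi$.
By Lemma~\ref{lem:null}, $\pi$ is a subquotient of some $I(\bd,\nu)$ with $|\zeta_\bd|=|\re\zeta|$.
Then $\re\nu=0$, so this module is unitary and $\pi$ is a direct summand.
\end{proof}

\end{document}
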